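# Decomposing smoothed third-order tensors of superlinear rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Known polynomial-time algorithms decompose generic or smoothed $n\times n\times n$ tensors up to rank $(2-\varepsilon)n$. For random components they reach rank about $n^{3/2}$. We give a polynomial-time algorithm for smoothed tensors of superlinear rank. If arbitrary components are perturbed by noise of size $\rho$, it recovers all of them up to rank $\rho^{O(1)}n^{5/4-\varepsilon}$. Given second moments as well, it reaches rank $\rho^{O(1)}n^{3/2-\varepsilon}$, matching the exponent for random components.

## 1. The problem and the result

Fix $0<\rho\le1$. An adversary chooses vectors $\bar a_j,\bar b_j,\bar c_j\in\mathbb R^n$ of norm at most 1 and weights $\lambda_j\in[\rho,1]$, for $j=1,\dots,r$. Independent $N(0,\rho^2I/n)$ noise is added to each vector, giving $a_j,b_j,c_j$. The task is to recover the summands of
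$$T=\sum_{j=1}^r\lambda_j\,a_j\otimes b_j\otimes c_j .$$
This is the smoothed model of Bhaskara, Charikar, Moitra and Vijayaraghavan [2].

**Previous results.**

- Simultaneous diagonalization handles generic tensors with $r\le n$ [4]. It is stable in the smoothed model for $r\le n/2$ [2]. Going beyond $n$ was posed as an open problem in [3].
- For generic components, and hence for smoothed ones with exact input, Koiran [5] reached $4n/3$. Kothari, Moitra and Wein [6] reached $(2-\varepsilon)n$. To my knowledge this is the best bound for smoothed tensors, even for constant $\rho$.
- Tensors satisfying Kruskal's condition can now be decomposed in polynomial time [7], but that condition forces $r<3n/2$. Linear flattenings, the tool of [6], cannot pass $2n$ [8].
- For independent uniformly random components, rank $n^{3/2}/\mathrm{polylog}\,n$ is achievable [9–12]. The algorithm of [14] goes further in superpolynomial time. Wein [13] gives low-degree evidence that $3/2$ is the best exponent for polynomial time.

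Kothari, Moitra and Wein highlight the gap between the random model and the smoothed and generic models. The random-case algorithms rely on the maxima of $T$ over unit vectors lying near the components. This can fail in the smoothed model, for example when the unperturbed components form large clusters.

**Theorem 1.** There is an absolute constant $c$ such that the following holds for all fixed $\varepsilon,D>0$ and all large $n$. A randomized polynomial-time algorithm, given $T$, $r$ and $\rho$, outputs all $r$ summands to Frobenius error $n^{-D}$, with probability at least $1-n^{-D}$, in each of these cases.

- **(a)** $r\le\rho^c n^{5/4-\varepsilon}$.
- **(b)** $r\le\rho^c n^{3/2-\varepsilon}$, and the second moments $\sum\lambda_ja_ja_j^\top$, $\sum\lambda_jb_jb_j^\top$, $\sum\lambda_jc_jc_j^\top$ are also given.
- **(c)** $r\le\rho^c n^{3/2-\varepsilon}$, and the three unperturbed factor matrices have squared operator norm at most $\max(1,r/n)\,\mathrm{polylog}\,n$.

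The same holds for symmetric tensors, where $a_j=b_j=c_j$. Each input entry may be corrupted adversarially by $n^{-D'}$, for a constant $D'=D'(\varepsilon,D)$.

For $\rho=n^{-o(1)}$, part (b) recovers a smoothed distribution on $n^{3/2-\varepsilon}$ points from its second and third moments. Part (c) contains the random model, so its exponent is optimal if the threshold suggested by [13] is correct.

**What remains open.** The rank bound is superlinear only for $\rho\ge n^{-c'}$, where $c'>0$ is a small absolute constant. For smaller $\rho$, and for generic tensors, I do not improve on [6]. I also do not know whether $5/4$ in (a) can be raised to $3/2$.

**Method.** The starting point is the argument of Bonhomme, Jochmans and Robin [1]: take independent views, whiten with a lower-order table, and diagonalize the slices jointly. Their diagonalizer supplies vectors dual to the components, and the slice of $T$ along a dual vector has rank one.

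For $r>n$, exact duals do not exist. Smoothing creates approximate duals, whose slices have rank one up to a small error in operator norm. We impose this property in a semidefinite program whose objective is learned from independent views. A constant number of rounds produces higher moments of the components, to which the method of [1] then applies.

I also borrow three ideas. Diagonalizing pseudo-moments comes from [10], the rearrangement in Lemma 4(b) from [9], and the "golfing" construction in Lemma 7 from Gross [15].

## 2. Conventions and tools

Put
$$K=n^{\varepsilon/c}/\rho,\qquad \sigma=\max(1,r/n),\qquad \tau=\begin{cases}\sigma^2&\text{in case (a)},\\ \sigma&\text{otherwise},\end{cases}\qquad \delta=\tau/\sqrt n .$$
The hypotheses give $K^c\le n^{3/2}$ and $\delta\le K^{-c/3}$.

We write $X\lesssim Y$ for $X\le K^{O(1)}Y$, with an absolute exponent that does not depend on $c,\varepsilon,D$. This absorbs logarithms and all constants depending on $\varepsilon,D$. We write $X\asymp Y$ if both $X\lesssim Y$ and $Y\lesssim X$. We choose $c$ last, so that $\delta^{1/100}$ is smaller than every $K^{-O(1)}$ that occurs.

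Probabilistic bounds hold with probability $1-n^{-\omega(1)}$, and we use polynomially many of them.

The columnwise tensor product is $\odot$, the entrywise product is $\circ$, and $\operatorname{col}(U)$ is the largest column norm of $U$. Recall that $\|U\odot W\|\le\operatorname{col}(U)\|W\|$. A matrix with $r$ columns is **tame** if
$$\operatorname{col}(U)\lesssim1\quad\text{and}\quad\|U\|^2\lesssim\tau .$$
A tensor with three tame factor matrices has all three flattenings of norm $\lesssim\tau$.

We use two standard facts.

**(G1)** [16, §3.2] Let $Q$ be a polynomial of degree at most 4 in Gaussian variables, with values in a normed space. Then $\Pr(\|Q\|>t\,\mathbb E\|Q\|)\le 2e^{-\Omega(\sqrt t)}$ and $\Pr(\|Q\|\ge\frac12\mathbb E\|Q\|)=\Omega(1)$. Thus $\lesssim$-bounds in mean and with high probability are equivalent.

**(G2)** [17] For independent standard Gaussians $g_i$ and matrices $M_i$ of polynomial size,
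$$\Big\|\sum g_iM_i\Big\|^2\lesssim\Big\|\sum M_iM_i^\top\Big\|+\Big\|\sum M_i^\top M_i\Big\| .$$
We call the two terms on the right the variances. They are the squared norms of the horizontal and vertical concatenations of the $M_i$.

### Blocks and their duals

Take a large constant number of disjoint sets of $n_0=\Theta(n)$ coordinates, and assign each set to one mode. A **block** is the restriction of that mode's factor matrix to such a set. It has the form $A=\bar A+\rho G$, where $G$ has independent $N(0,1/n)$ entries. Distinct blocks are independent, also in the symmetric case.

Let $P$ be a fixed orthogonal projector of rank at least $n_0/2$ such that $P\bar A$ is tame. One choice is the projector $P_0$ that removes the top $\lfloor n_0/4\rfloor$ left singular vectors of $\bar A$; it gives $\|P_0\bar A\|^2\lesssim\sigma$. Define
$$\Gamma=\frac{n}{\rho\operatorname{tr}P}\,PG,\qquad E=\Gamma^\top A-I .$$
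The columns $\gamma_j$ are independent centered Gaussians with covariance $\lesssim I/n$. These objects are used only in the analysis. All estimates below remain valid if $a_j,\gamma_j$ are replaced by $\nu_ja_j,\gamma_j/\nu_j$, for fixed $\nu_j\asymp1$.

**Decoupling.** Let $G'$ be an independent copy of $G$, and let $G_\pm=(G\pm G')/\sqrt2$. Then
$$G^\top PG-G'^\top PG'=G_+^\top PG_-+G_-^\top PG_+ .$$
By Jensen's inequality, every seminorm $\Phi$ satisfies
$$\mathbb E\,\Phi(E)\le\mathbb E\,\Phi(\Gamma^\top P\bar A)+2\,\mathbb E\,\Phi(\Gamma^\top\rho PG').$$
By (G1), to bound $\Phi(E)$ it suffices to bound $\Phi(\Gamma^\top W)$ for a fixed tame $W$. If $P=P_0$, we may assume $\|W\|^2\lesssim\sigma$. Likewise, $\Gamma^\top\Gamma-\mathbb E\,\Gamma^\top\Gamma$ may be replaced by $\Gamma^\top\Gamma'$, with $\Gamma'$ an independent copy.

**Lemma 2.** Let $U$ and $H$ be fixed matrices with $r$ columns, $H$ square.

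1. $\Gamma$ is tame, $|E_{jk}|\lesssim n^{-1/2}$, and $|\langle\gamma_j,\gamma_k\rangle|\lesssim n^{-1/2}$ for $j\ne k$.
2. $\|U\odot\Gamma\|\lesssim\operatorname{col}(U)+\|U\|/\sqrt n$.
3. If all rows and columns of $H$ have norm $\lesssim\sqrt\tau$, then $\|H\circ E\|\lesssim\delta$.
4. If $U$ is tame and all its columns have norm $\gtrsim1$, then $\sigma_{\min}(U\odot PA)\gtrsim1$.

*Proof.* Part 1 is standard Gaussian concentration. In part 2 the variances are $\lesssim\|U\|^2/n$ and $\lesssim\operatorname{col}(U)^2$.

For part 3, the variances of $H\circ(\Gamma^\top W)$ are $\lesssim\tau/n$ and $\lesssim\|(H^\top H)\circ(W^\top W)\|/n\lesssim\tau^2/n$.

For part 4,
$$(U\odot\Gamma)^\top(U\odot PA)=\operatorname{diag}(|u_j|^2)+(U^\top U)\circ E .$$
Apply parts 2 and 3. ∎

### Pseudo-measures

A **pseudo-measure** of degree $d$ is a linear functional $\mu$ on polynomials of degree at most $d$, with $\mu(q^2)\ge0$. For a vector polynomial $q$, put $\|q\|_\mu=\mu(|q|^2)^{1/2}$. The Cauchy–Schwarz inequality holds for this seminorm.

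For a matrix polynomial $M$, write $[M]_\mu\le t$ if $\|Mq\|_\mu\le t\|q\|_\mu$ for all $q$ of admissible degree. This is a semidefinite constraint on $\mu$. Such bounds behave like operator norms:

- They add, multiply, and pass to transposes. For transposes, use $\|M^\top q\|_\mu^2\le\|q\|_\mu\|MM^\top q\|_\mu$.
- A bound for the vector of entries of $M$ implies the same bound for $M$.
- They are inherited by the pseudo-measure $\mu(\pi^2\,\cdot)$, for any polynomial $\pi$.

Each rule lowers the admissible degree by the degrees of the polynomials involved. We nest the rules a bounded number of times, so a large constant $d$ suffices.

We write $f\lesssim_{\rm sos}g$ if $K^{O(1)}g-f$ is a sum of squares. For a tensor $\Lambda$, let $\|\Lambda\|_{\rm sos}^2$ be the supremum of $\nu(|\Lambda(p,\cdot,q)|^2)$ over degree-4 pseudo-measures with $\nu(|p|^2|q|^2)\le1$. This norm lies between the injective and Frobenius norms. Applying a linear map to one mode multiplies it by at most the norm of that map.

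## 3. Whitening and views

**Lemma 3.** After setting aside a constant number of auxiliary blocks and conditioning on them, we can compute for each other block $A$ a positive definite matrix $\Omega$ that depends only on that block. For a suitable fixed projector $P$ as above,
$$\|\Omega\|\lesssim1,\qquad \Omega A\text{ is tame},\qquad\|\Omega^{-1}P\|\lesssim1 .$$

*Proof.* In case (c), take $\Omega=I$ and $P=P_0$. In case (b), take $P=P_0$ and
$$\Omega=(I+AQA^\top/\tau)^{-1/2}\tag{1}$$
with $Q=\operatorname{diag}(\lambda_j)$. The claims follow from $Q\gtrsim I$ and $\|PAQ^{1/2}\|^2\lesssim\tau$.

In case (a) we use (1) with a different $Q$. Take auxiliary blocks $A',C',B,C$ from the modes their letters indicate. Let $Q'$ be the Gram matrix of the vectors $\lambda_ja_j'\otimes c_j'$. Its diagonal is $\lesssim1$, and $Q'\gtrsim I$ by Lemma 2(4), applied with $U=P_0A'$.

The matrix $BQ'B^\top$ is a flattening of a subtensor of $T$ times its transpose, so it is known. Put $\Omega'=(I+BQ'B^\top/\tau)^{-1/2}$. Then $U=\Omega'B$ is tame.

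Let $\gamma_j$ be the duals of $B$ defined by its projector $P_0$. Decoupling gives
$$|Q'^{1/2}B^\top\gamma_j|^2\lesssim Q'_{jj}+\sigma\operatorname{tr}(Q')/n\lesssim\tau .$$
Hence $|\Omega'^{-1}\gamma_j|\lesssim1$. Since $\langle\Omega'^{-1}\gamma_j,u_j\rangle\ge1/2$, we get $|u_j|\gtrsim1$.

Now let $Q$ be the Gram matrix of the vectors $\lambda_ju_j\otimes c_j$. Then $Q\gtrsim I$ by Lemma 2(4), while $\operatorname{tr}Q\lesssim r$ and $\|Q\|\lesssim\tau$. For every block $A$ of the first mode, $AQA^\top$ is computable from $T$ and $\Omega'$.

We have $\|P_0\bar AQ^{1/2}\|_F^2\lesssim\sigma r$. Obtain $P$ from $P_0$ by also removing the top $\lfloor n_0/4\rfloor$ left singular vectors of this matrix. Then
$$\|PAQ^{1/2}\|^2\lesssim\sigma r/n+\|Q\|+\operatorname{tr}(Q)/n\lesssim\tau,$$
as required. The other modes are treated in the same way. ∎

A **view** consists of $L+1$ whitened blocks of one mode, numbered $0,\dots,L$, where $L$ is a large constant. For a vector $v$ in a view, $v^0$ denotes its block-0 part, padded with zeros.

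Fix one view from each mode. From now until Section 7, $a_j,b_j,c_j$ denote the whitened components in these views, scaled so that
$$|a_j^0|=|b_j^0|=|c_j^0|=1 .$$
The factor matrices $A,B,C$ are the corresponding stacked matrices, and $T$ denotes the known whitened subtensor
$$T=\sum_jw_j\,a_j\otimes b_j\otimes c_j .$$

The scaling factors depend only on block 0, and we condition on these blocks. The factors are $\asymp1$, because each whitened column has inner product at least $1/2$ with $\Omega^{-1}\gamma_j$. So $A,B,C$ are tame and $w_j\asymp1$. Lemma 2(4) and $\|P\Omega^{-1}\|\lesssim1$ give
$$\sigma_{\min}(A\odot A)\gtrsim1,\qquad\sigma_{\min}(B\odot C)\gtrsim1,\tag{2}$$
and likewise for the other modes. For the first bound, use blocks 0 and 1.

Each block $i\ge1$ supplies **duals** $X=\Omega^{-1}\Gamma$, rescaled inversely to the components and padded with zeros. They satisfy $X^\top A=I+E^A$. Define $Y,Z,E^B,E^C$ similarly. Since $\|\Omega^{-1}P\|\lesssim1$, the duals are tame and satisfy Lemma 2(2). We use block 1 unless stated otherwise.

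## 4. Test tensors

Fix a block index $i\ge1$. For a matrix $U$, put
$$\Lambda_U=\sum_ju_j\otimes y_j\otimes z_j .$$
Call $U$ **admissible** if it is tame and does not depend on block $i$ of the second and third views. The **jet** of a tensor $\Lambda$ at $j$ is
$$\big(\Lambda(\cdot,b_j,c_j),\ \Lambda(a_j,\cdot,c_j),\ \Lambda(a_j,b_j,\cdot)\big).$$
All statements about test tensors also hold with the modes permuted.

**Lemma 4.** Let $U$ be admissible.

**(a)** $\|T(x_j,\cdot,\cdot)-w_jb_jc_j^\top\|\lesssim\delta$ for every $j$.

**(b)** $|\Lambda_U(p,\cdot,q)|^2\lesssim_{\rm sos}\sum_j\langle u_j,p\rangle^2\langle z_j,q\rangle^2+\delta|p|^2|q|^2$. Consequently $\|\Lambda_U\|_{\rm sos}\lesssim\operatorname{col}(U)+\sqrt\delta$.

**(c)** $\|\sum_jf_j\,x_j\otimes y_j\otimes z_j\|_{\rm sos}\lesssim1$ simultaneously for all $f\in[-1,1]^r$.

**(d)** With $s_{jk}=T(\cdot,y_j,z_k)-\mathbf 1_{j=k}w_ja_j$,
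$$\sum_{j,k}\langle u_j,p\rangle^2\langle u_k,p\rangle^2\langle s_{jk},q\rangle^2\lesssim_{\rm sos}\delta^2|p|^4|q|^2 .$$

**(e)** The jet of $\Lambda_U$ at $j$ is $(u_j,\langle u_j,a_j\rangle y_j,\langle u_j,a_j\rangle z_j)$ plus the $j$th columns of three error matrices. Each error matrix is $\delta$ times a tame matrix. Moreover, their Frobenius norms are $\lesssim\delta\|U\|_F$ simultaneously for all $U$, admissible or not.

*Proof.* (a) The difference is $\sum_kE^A_{jk}w_kb_kc_k^\top$. After decoupling, it is the contraction of $\gamma_j$ with a tensor having three tame factors. Both variances are $\lesssim\tau^2/n$.

(b) We may replace $y_j$ by its Gaussian preimage $\gamma_j$. Let $H=\Gamma^\top\Gamma-\mathbb E\,\Gamma^\top\Gamma$. Then the left side equals
$$\sum_j\mathbb E|\gamma_j|^2\,\langle u_j,p\rangle^2\langle z_j,q\rangle^2+(p\otimes q)^\top O\,(p\otimes q),\qquad O=\sum_{j,k}H_{jk}(u_j\otimes z_k)(u_k\otimes z_j)^\top .$$
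Replace $H$ by $\Gamma^\top\Gamma'$. Up to a fixed permutation of columns, the coefficient of $\Gamma_{lj}$ in $O$ is $u_jz_j^\top\otimes M_l$, where $M_l=\sum_k\Gamma'_{lk}z_ku_k^\top$. By Lemma 2(2),
$$\Big\|\sum_lM_lM_l^\top\Big\|=\|Z(\Gamma'\odot U)^\top\|^2\lesssim\tau,\qquad\Big\|\sum_lM_l^\top M_l\Big\|=\|U(\Gamma'\odot Z)^\top\|^2\lesssim\tau .$$
Both variances of $O$ are therefore $\lesssim\tau^2/n$, and $\|O\|\lesssim\delta$. The consequence follows by applying Lemma 2(2) to $U\odot Z$.

(c) Replace $x_j\otimes y_j\otimes z_j$ by the product $t_j$ of the three Gaussian preimages. The $t_j$ are independent and symmetrically distributed. The maximum over $f$ equals $\sup_N\sum_j|\langle N,t_j\rangle|$, where $N$ ranges over the dual unit ball.

Every such $N$ has $\|N\|_F\le1$, so $\sum_j\mathbb E|\langle N,t_j\rangle|\lesssim rn^{-3/2}\le1$. By symmetrization and the contraction principle [16, Lemma 6.3 and Theorem 4.12], the mean of the supremum is $\lesssim1+\mathbb E\|\sum_jt_j\|_{\rm sos}$. This is $\lesssim1$ by the proof of (b). Apply (G1).

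(d) We have
$$s_{jk}=w_jE^C_{kj}a_j+w_kE^B_{jk}a_k+\sum_lw_lE^B_{jl}E^C_{kl}a_l .$$
Each of the first two terms contributes $\lesssim_{\rm sos}(\tau^2/n)|p|^4|q|^2$, by tameness and Lemma 2(1).

Decouple $E^B$ and $E^C$ in turn. The third term becomes $S(\cdot,\gamma_j,\gamma_k')$ for a fixed tensor $S$ with tame factors. It suffices to bound by $\lesssim\delta$ the norm of the matrix whose row $(j,k)$ is $u_j\otimes u_k\otimes S(\cdot,\gamma_j,\gamma_k')$.

Apply (G2) twice. Each of the two Gaussian indices is appended to either the row index or the column index. Appending it to the rows gives a tensor factor of norm $\|U\|$, and appending it to the columns gives one of norm $\operatorname{col}(U)$. The remaining factor is a flattening $S_{(1)},S_{(2)},S_{(3)}$, or $S$ as a vector. So the norm is
$$\lesssim\frac1n\Big(\|U\|^2\|S_{(1)}\|+\|U\|\,\|S_{(2)}\|+\|U\|\,\|S_{(3)}\|+\|S\|_F\Big)\lesssim\frac{\tau^2+\tau\sqrt n}{n}\lesssim\delta .$$

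(e) The first two error matrices are $UN$ and $YN'$, where
$$N=(I+E^B)\circ(I+E^C)-I,\qquad N'=(U^\top A)\circ E^C .$$
The third is analogous to the second. By Lemma 2(1) and 2(3), both $N$ and $N'$ have operator norm $\lesssim\delta$ and column norms $\lesssim\sqrt{\tau/n}$. This proves the first claim. For every $U$, we have $\|UN\|_F\le\|U\|_F\|N\|$ and $\|YN'\|_F\lesssim\|Y\|\,\|A\|\,\|U\|_F/\sqrt n$. ∎

## 5. The semidefinite program

The unknown is a pseudo-measure $\mu$ of large constant degree $d$ in vector variables $a,b,c,x,y,z$. For a suitable $K_1=K^{O(1)}$, impose the following constraints.

- **(P1)** The bounds $[a]_\mu,\dots,[z]_\mu\le K_1$ hold. The functional $\mu$ vanishes on multiples of $|a^0|^2-1$, $|b^0|^2-1$ and $|c^0|^2-1$. Also $\mu(q^2\langle x,a\rangle)\ge0$ for all $q$.
- **(P2)** Each of $T(x,\cdot,\cdot)-bc^\top$, $T(\cdot,y,\cdot)-ac^\top$ and $T(\cdot,\cdot,z)-ab^\top$ has $[\,\cdot\,]_\mu\le K_1\delta$.
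- **(P3)** $\mu(a\otimes b\otimes c)=T$.
- **(P4)** $\mu(aa^\top),\mu(bb^\top),\mu(cc^\top)\preceq K_1\tau I$, and $\mu\big((y\otimes z)(y\otimes z)^\top\big)\preceq K_1I$.

Let $\mu^*$ put mass $w_j$ at $(a_j,b_j,c_j,x_j/w_j,y_j/w_j,z_j/w_j)$. It is feasible by Lemmas 2(2) and 4(a). Every feasible $\mu$ has $\mu(1)=\mu(|a^0|^2)\le n^{O(1)}$.

Call an error **negligible** if it can be made smaller than any fixed power of $1/n$ by increasing $L$ and $d$. The pseudo-measures constructed in the next lemma are applied only to polynomials of absolutely bounded degree with coefficients $n^{O(1)}$. In its statement and afterwards, we omit negligible additive errors.

**Lemma 5 (localization).** For every feasible $\mu$ there are pseudo-measures $\mu_0,\dots,\mu_r$ with the following properties.

1. $\mu=\sum_{j\ge0}\mu_j$ on polynomials in $a,b,c$ that are invariant under negating any two of these vectors.
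2. For $j\ge1$, $\mu_j$ satisfies the three unit-norm constraints, has mass $\lesssim1$, and has $[a-a_j],[b-b_j],[c-c_j]\lesssim\delta$.
3. $\mu_0$ satisfies (P1) and (P2), and has $[\langle x,a_j\rangle],[\langle y,b_j\rangle],[\langle z,c_j\rangle]\lesssim\delta$ for all $j$.

*Proof.* Write $f\approx g$ for $[f-g]_\mu\lesssim\delta$. Fix $j$ and put
$$\alpha_1=\langle x_j,a\rangle,\qquad\alpha_2=\langle y_j,b\rangle,\qquad\alpha_3=\langle z_j,c\rangle .$$
Compute $T(\cdot,y,z_j)$ once by (P2) and once by Lemma 4(a). This gives $\alpha_3a\approx w_j\langle y,b_j\rangle a_j$. Taking the inner product with $x_j$ and substituting back,
$$w_j\langle y,b_j\rangle\approx\alpha_1\alpha_3,\qquad\alpha_3(a-\alpha_1a_j)\approx0 .\tag{3}$$
The inner product of the second relation with $a^0+\alpha_1a_j^0$ gives $\alpha_3(1-\alpha_1^2)\approx0$. These relations hold for every permutation of the modes. Hence $\alpha_1^2\approx\alpha_2^2\approx\alpha_3^2$ and $\alpha_i^3\approx\alpha_i$.

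For $s\in\{\pm1\}^3$, put $\pi_{j,s}=\prod_i(\alpha_i^2+s_i\alpha_i)/2$. Then
$$\pi_{j,s}^2\approx\pi_{j,s},\quad\pi_{j,s}\alpha_i\approx s_i\pi_{j,s},\quad\pi_{j,s}(a-s_1a_j)\approx0,\quad\alpha_i\sum_s\pi_{j,s}\approx\alpha_i,\tag{4}$$
and similarly for $b,c$. The product of two distinct $\pi_{j,s}$ is $\approx0$. For equal $j$, this follows from the second relation in (4). For $j\ne k$, it follows from the third relation and $|\langle x_k,a_j\rangle|\lesssim\delta$.

Now replace each $\pi$ by $\pi'=3\pi^2-2\pi^3$, the classical idempotent-lifting map. We have $[\pi]_\mu\le2$, and
$$\pi'-\pi=(\pi^2-\pi)(1-2\pi),\qquad\pi'^2-\pi'=(\pi^2-\pi)^2(4\pi^2-4\pi-3).$$
Also $\pi'$ is divisible by $\pi^2$. So, up to absolute constants, this step squares the bounds on the idempotency defects and on the pairwise products. After a constant number of steps these are negligible, and (4) still holds.

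Put $\pi_0=1-\sum_{j,s}\pi_{j,s}$. The pseudo-measures $\mu(\pi^2\,\cdot)$, including the one for $\pi_0$, sum to $\mu$ up to negligible error. Since $\pi^2-\pi$ is negligible, a bound $[\pi M]_\mu\le t$ gives $[M]\le t$ under $\mu(\pi^2\,\cdot)$.

Let $\mu_0=\mu(\pi_0^2\,\cdot)$. The last relation in (4) gives $\pi_0\alpha_i\approx0$. Property 3 then follows from (3).

Under $\mu(\pi_{j,s}^2\,\cdot)$, (3) and (4) show that $\langle x,a\rangle$ is within $\lesssim\delta$ of $s_1s_2s_3/w_j$. By (P1), this piece has negligible mass if $s_1s_2s_3=-1$. Similarly, $\langle y,b_j\rangle\langle z,c_j\rangle$ is within $\lesssim\delta$ of $\pm w_j^{-2}$, so (P4) bounds its mass by $\lesssim1$.

Finally, push each piece with $s_1s_2s_3=1$ forward under $(a,b,c)\mapsto(s_1a,s_2b,s_3c)$. Let $\mu_j$ be the sum of these four pieces. ∎

Write $m_j=\mu_j(1)$. The spurious part $\mu_0$ has little effect on test tensors.

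**Lemma 6.** For admissible $U$, $|\mu_0(\Lambda_U(a,b,c))|\lesssim\delta^{1/4}m_0$.

*Proof.* All bounds are under $\mu_0$. Let $\Theta=\operatorname{diag}(U^\top a)$, $p=\Theta Y^\top b$ and $q=\Theta Z^\top c$. Since $\Theta Y^\top v=(U\odot Y)^\top(a\otimes v)$, we have $[\Theta Y^\top]\lesssim1$. Likewise $[\Theta Z^\top]\lesssim1$.

By (P2), $pq^\top$ is within $\lesssim\delta$ of
$$\Theta Y^\top T(x,\cdot,\cdot)Z\Theta=\Theta\operatorname{diag}(w_j\langle x,a_j\rangle)\Theta+\Theta\big(\langle x,s_{jk}\rangle\big)_{j,k}\Theta .$$
Both terms are $\lesssim\delta$, by Lemmas 5(3) and 4(d). Thus $|p|^2|q|^2=p^\top(pq^\top)q$ is $\lesssim\delta$.

Apply Lemma 4(b) once as stated and once with the last two modes exchanged. This gives
$$\mu_0\big(\Lambda_U(a,b,c)^4\big)\lesssim\mu_0\big((|p|^2+\delta)(|q|^2+\delta)\big)\lesssim\delta m_0 .$$
Apply Cauchy–Schwarz twice. ∎

## 6. One round contracts the error

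Under $\mu_j$, for $j\ge1$, write $\xi=a-a_j$, $\eta=b-b_j$ and $\zeta=c-c_j$. Put $\bar\xi_j=\mu_j(\xi)$, and define $\bar\eta_j,\bar\zeta_j$ similarly. Sums over $j$ now start at 1. Define
$$e_j=m_j-w_j,\qquad V=\sum_j\mu_j(|\xi|^2+|\eta|^2+|\zeta|^2),\qquad J=V+m_0 .$$
Lemma 5, Cauchy–Schwarz and (P4) give
$$|\bar\xi_j|^2\lesssim\mu_j(|\xi|^2)\lesssim\delta^2,\qquad\sum_j\mu_j(\xi\xi^\top)\lesssim\tau I,\qquad\langle a_j^0,\xi\rangle=-\tfrac12|\xi^0|^2\ \text{ under }\mu_j .\tag{5}$$

For any tensor $\Lambda$, (P3) says that $\mu$ and $\mu^*$ agree on $\Lambda(a,b,c)$. Expanding around the components gives
$$\sum_j\Big(e_j\Lambda(a_j,b_j,c_j)+\big\langle\operatorname{jet}_j\Lambda,(\bar\xi_j,\bar\eta_j,\bar\zeta_j)\big\rangle\Big)=-\operatorname{Rem}(\Lambda),\tag{6}$$
where
$$\operatorname{Rem}(\Lambda)=\mu_0(\Lambda(a,b,c))+\sum_j\mu_j\big(\Lambda(a_j,\eta,\zeta)+\Lambda(\xi,b_j,\zeta)+\Lambda(\xi,\eta,c_j)\big)+\sum_j\mu_j(\Lambda(\xi,\eta,\zeta)).$$
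By Cauchy–Schwarz, these three terms are respectively
$$\lesssim\|\Lambda\|_{\rm sos}\,m_0,\qquad\lesssim\|\Lambda\|_{\rm sos}V,\qquad\lesssim\delta\|\Lambda\|_{\rm sos}V .\tag{7}$$
Combining (6) with Lemma 4(e), we get for every $U$
$$\Big|\sum_j\Big(\langle u_j,\bar\xi_j\rangle+\langle u_j,a_j\rangle\big(e_j+\langle y_j,\bar\eta_j\rangle+\langle z_j,\bar\zeta_j\rangle\big)\Big)\Big|\lesssim\delta\|U\|_F\big(|e|+\sqrt V\big)+|\operatorname{Rem}(\Lambda_U)| .\tag{8}$$

**Lemma 7 (masses).** Every feasible $\mu$ satisfies $|e|^2\lesssim J$ and $|\sum_je_j|\lesssim V+\delta^{1/4}m_0$.

*Proof.* Use (8) with $u_j=e_jx_j$. Since $|e_j|\lesssim1$, Lemma 4(c) and (7) give
$$|e|^2\lesssim|e|\sqrt V+\delta|e|^2+J .$$
This proves the first claim.

For the second, we build a tensor whose jet at each $j$ is $(a_j^0,b_j^0,c_j^0)$, up to negligible error. Call a family $(u_j,u_j',u_j'')$ a *target* if
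$$\langle u_j,a_j\rangle=\langle u_j',b_j\rangle=\langle u_j'',c_j\rangle=:f_j\quad\text{for all }j .$$
The desired family is a target, and so are the jets of any tensor. The *size* of a target is the largest value of $\operatorname{col}(\cdot)$ or $\|\cdot\|/\sqrt\tau$ among its three matrices. The initial size is $\lesssim1$.

At stage $i=1,\dots,L$, suppose the current target is supported on blocks $0,\dots,i-1$ and depends only on those blocks. Using the duals from block $i$, put
$$\Lambda_i=\sum_j\Big((u_j-2f_jx_j)\otimes y_j\otimes z_j+x_j\otimes u_j'\otimes z_j+x_j\otimes y_j\otimes u_j''\Big).$$
After division by the current size, this is a sum of three admissible test tensors, one for each mode. By Lemmas 4(e) and 2(1), subtracting its jets multiplies the size of the target by at most $K^{O(1)}\delta\le\sqrt\delta$. The new target is supported on blocks $0,\dots,i$ and depends only on them.

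After $L$ stages the target is negligible. Let $\Lambda=\sum_i\Lambda_i$. Lemmas 4(b) and 6 and the bounds (7), applied to each test tensor, give $|\operatorname{Rem}(\Lambda)|\lesssim V+\delta^{1/4}m_0$. By the last identity in (5), the left side of (6) is $\sum_je_j+O(V)$. ∎

An **estimate** for the first view is an orthogonal projector $R$ on its tensor square, with $r$-dimensional kernel. Its error is
$$\operatorname{err}(R)=\sum_j|R(a_j\otimes a_j)|^2 .$$
Given estimates $R_A,R_B,R_C$ for the three views, one **round** minimizes
$$\mu\Big(|R_A(a\otimes a)|^2+|R_B(b\otimes b)|^2+|R_C(c\otimes c)|^2+\delta^{1/8}\Big)\tag{9}$$
subject to (P1)–(P4). It returns the estimate $R'$ whose kernel is spanned by the top $r$ eigenvectors of $\mathcal M=\mu\big((a\otimes a)(a\otimes a)^\top\big)$.

**Proposition 8.** Suppose each of $R_A,R_B,R_C$ does not depend on the other two views. Let $\Delta$ be the sum of their errors. Then the minimizer of (9) satisfies
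$$J\lesssim\delta^{1/8}\Delta\qquad\text{and}\qquad\operatorname{err}(R')\lesssim J .$$

*Proof.* Put $h=\delta^{1/4}$, $R=R_A$, $\phi=a\otimes a$, $\phi_j=a_j\otimes a_j$ and $f_j=|R\phi_j|^2$. Under $\mu_j$,
$$|R\phi|^2=f_j+\langle g_j,\xi\rangle+2\langle R\phi_j,\xi\otimes\xi\rangle+|R(\phi-\phi_j)|^2,\tag{10}$$
where $|g_j|^2\lesssim f_j\lesssim1$. Neither $f_j$ nor $g_j$ depends on the other two views. By (5), the third term contributes $\lesssim\delta\sqrt{\Delta V}$ in total. We treat the other three terms in turn.

*Step 1: $|\sum_jf_je_j|\lesssim h(\Delta+J)$.*

Use (8) with $u_j=f_jx_j$. This $U$ is admissible and $\|U\|_F^2\lesssim\Delta$. The terms containing $\bar\xi_j,\bar\eta_j,\bar\zeta_j$ or $\langle x_j,a_j\rangle-1$ total $\lesssim\delta\Delta$.

The slice $\Lambda_U(a_j,\cdot,\cdot)=Y\operatorname{diag}_k(f_k\langle x_k,a_j\rangle)Z^\top$ has norm $\lesssim f_j+\delta$. The same holds in the other modes. So the quadratic part of $\operatorname{Rem}(\Lambda_U)$ is $\lesssim\delta(\Delta+V)$. The cubic part is $\lesssim\delta V$ by (7), and the $\mu_0$ part is $\lesssim hm_0$ by Lemma 6. Since $|e|^2\lesssim J$, the claim follows.

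*Step 2: $|\sum_j\langle g_j,\bar\xi_j\rangle|\lesssim h(\Delta+J)$.*

Indices with $|g_j|>h$ contribute $\lesssim\delta\Delta/h$. Replace those $g_j$ by zero.

Let $\Pi_1$ project onto the left singular vectors of the matrix $(g_j)$ whose singular values exceed $\sqrt\tau/h$. Its rank is $\lesssim h^2\Delta/\tau$. By (5), $\sum_j|\Pi_1\bar\xi_j|^2\lesssim h^2\Delta$. Hence the vectors $\Pi_1g_j$ contribute $\lesssim h\Delta$.

Put $g_j'=(I-\Pi_1)g_j$ and $u_j=g_j'-\langle g_j',a_j\rangle a_j^0$. Replacing $g_j'$ by $u_j$ changes the sum by $\lesssim hV$, by (5). Now $\langle u_j,a_j\rangle=0$, $\operatorname{col}(U)\lesssim h$ and $\|U\|_F^2\lesssim\Delta$. The matrix $hU$ is admissible, so Lemma 4(b) gives
$$\|\Lambda_U\|_{\rm sos}\lesssim h+\sqrt\delta/h\lesssim h .$$
Apply (7) and (8).

*Step 3: $V_A:=\sum_j\|\xi\|_{\mu_j}^2\lesssim\sum_j\|R(\phi-\phi_j)\|_{\mu_j}^2+\delta(\Delta+V)$.*

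Under $\mu_j$, write $\xi=\xi'+ta_j$ with $\xi'\perp a_j$. By (5), $t=-\frac12|\xi^0|^2-\langle a_j^0,\xi'\rangle$. Since $[\xi]\lesssim\delta$, it follows that $\|\xi\|_{\mu_j}\lesssim\|\xi'\|_{\mu_j}$. Also,
$$\langle x_j\otimes\xi',\phi-\phi_j\rangle=\langle x_j,a\rangle|\xi'|^2,\qquad[\langle x_j,a\rangle-1]\lesssim\delta .$$
Insert $I=R+(I-R)$ into this inner product, sum over $j$, and apply Cauchy–Schwarz. We obtain
$$V_A\lesssim\sum_j\|R(\phi-\phi_j)\|_{\mu_j}^2+\langle I-R,\mathcal N\rangle,\qquad\mathcal N=\sum_jx_jx_j^\top\otimes\Sigma_j,\quad\Sigma_j=\mu_j(\xi'\xi'^\top).$$
By (5) and the tameness of $A$, we have $\operatorname{tr}\Sigma_j\lesssim\delta^2$ and $\|\sum_j\Sigma_j\|\lesssim\tau$.

Let $\Pi$ project onto the span of the $\phi_k$. By (2) and $\Sigma_ja_j=0$,
$$\langle\Pi,\mathcal N\rangle\lesssim\sum_j\sum_{k\ne j}\langle x_j,a_k\rangle^2\,a_k^\top\Sigma_ja_k\lesssim\tau V/n .$$
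The projectors $I-R$ and $\Pi$ both have rank $r$. So (2) gives
$$\|I-R-\Pi\|_F^2=2\|R\Pi\|_F^2\lesssim\Delta .$$
Finally, replacing $x_j$ by its Gaussian preimage and using Lemma 2(1),
$$\|\mathcal N\|_F^2\lesssim\sum_j\|\Sigma_j\|_F^2+\frac1n\Big\|\sum_j\Sigma_j\Big\|_F^2\lesssim\delta^2V .$$
Thus $\langle I-R,\mathcal N\rangle\lesssim\delta^2V+\delta\sqrt{\Delta V}$, which proves Step 3.

*Step 4: comparison with $\mu^*$.*

The value of (9) at $\mu$ is at most its value at $\mu^*$. Apply (10) and Steps 1–3 in all three modes, and drop the nonnegative terms $\mu_0(|R\phi|^2)$. This gives
$$K^{-O(1)}V+\delta^{1/8}\Big(m_0+\sum_je_j\Big)\le K^{O(1)}h(\Delta+J).$$
By Lemma 7 and the choice of $c$, the left side is at least $\frac12\delta^{1/8}J$. Absorbing the term in $J$ on the right gives $J\lesssim\delta^{1/8}\Delta$.

*Step 5: the new estimate.*

The choice of $R'$ gives $\langle R',\mathcal M\rangle\le\langle I-\Pi,\mathcal M\rangle\lesssim J$. Therefore
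$$\sum_jm_j|R'\phi_j|^2\le2\langle R',\mathcal M\rangle+2\sum_j\|\phi-\phi_j\|_{\mu_j}^2\lesssim J .$$
The number of indices with $m_j<w_j/2$ is $\lesssim|e|^2\lesssim J$, and each has $|R'\phi_j|^2\lesssim1$. Hence $\operatorname{err}(R')\lesssim J$. ∎

## 7. Proof of Theorem 1

**Iteration.** A level-0 estimate for a view is any fixed estimate. Its error is $\lesssim r$.

To compute a level-$(t+1)$ estimate for a view, take two unused views from the other modes. Compute level-$t$ estimates for all three, using disjoint sets of further views, and then run one round. This ensures the independence required by Proposition 8.

Each level multiplies the error bound by at most $\delta^{1/10}\le n^{-\varepsilon/30}$, up to a negligible term. So for any constant $D_1$, a constant number of levels gives a final solution with $J\le n^{-D_1}$. This uses a constant number of blocks and of semidefinite programs, each of polynomial size.

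**Simultaneous diagonalization.** Let $v=b\otimes c$, draw a standard Gaussian vector $\theta$, and form
$$M_0=\mu(vv^\top),\qquad M_1=\mu(\langle\theta,a\rangle^2vv^\top).$$
By Lemmas 5 and 7, these are within $n^{O(1)}\sqrt J$ of
$$(B\odot C)\operatorname{diag}(w_j)(B\odot C)^\top\quad\text{and}\quad(B\odot C)\operatorname{diag}(w_j\langle\theta,a_j\rangle^2)(B\odot C)^\top .$$
By (2), $B\odot C$ has full column rank and polynomial condition number. We are now in the setting of [1].

Whiten $M_1$ by the rank-$r$ part of $M_0$ and diagonalize. With exact moments, the eigenvalues are $\langle\theta,a_j\rangle^2$, and undoing the whitening sends the eigenvectors to $\pm\sqrt{w_j}\,b_j\otimes c_j$.

Testing against $x_j$ shows that $|a_j\pm a_k|\gtrsim1$ for $j\ne k$. So with probability at least $1/2$, all eigenvalue gaps are at least $n^{-O(1)}$. Try $n$ values of $\theta$ and keep the one with the largest minimum gap. Standard eigenvector perturbation bounds then give each $\pm\sqrt{w_j}\,b_j\otimes c_j$ to error $n^{O(1)}\sqrt J$.

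It remains to return to the original coordinates. Restrict the original tensor to the second and third views, keeping its entire first mode. Least squares against the recovered vectors gives the original first factors up to scale. Restricting these to the first view and repeating gives the original second factors up to scale. A last regression gives the third factors with the matching scale.

By (2), all three systems have polynomial condition number. Taking $D_1$ large gives error $n^{-D}$ in every summand.

**Noise and precision.** First round the input entries to a randomly shifted grid of mesh $n^{-D_2}$, with $D_2$ a large constant. If $D'\ge D_2+D+4$, then with probability $1-O(n^{-D-1})$ the result equals the rounding of the uncorrupted input. The corruption therefore creates no dependence between blocks.

Rounding changes each $\Omega^{-2}$ negligibly, which preserves Lemma 3. Relax (P3) by the resulting negligible error in $T$, and increase $K_1$ slightly. Constraint (P3) was used only in (6), against tensors of polynomial norm, so the proof is unaffected.

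The feasible sets are polynomially bounded. The ellipsoid method solves the programs deterministically, with exponentially small errors in feasibility and optimality, and these errors are also negligible. ∎
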